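\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{LEMMA}[section]
\newtheorem{proposition}[lemma]{PROPOSITION}
\newtheorem{corollary}[lemma]{COROLLARY}
\newtheorem{theorem}[lemma]{THEOREM}
\newtheorem{remarks}[lemma]{REMARKS}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\dist}{\operatorname{dist}}

\title{Polar sets and Littlewood's one sphere problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a bounded continuous function on an open set $U$ in $\R^d$. Suppose that every $x\in U$ is the center of at least one closed ball in $U$ on whose boundary $f$ has mean $f(x)$. Littlewood asked whether $f$ must be harmonic. For the unit disc the answer is no (Hansen and Nadirashvili, 1994).

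We prove that the answer is yes in every dimension $d\ge3$ and for every open set $U\ne\R^d$, without any condition on the boundary or on the radii. On $\R^d$, the function is constant if the radii are at most $|x|+M$. The Borel sets on which the hypothesis may be dropped are exactly the polar sets. In particular, a set of finite $(d-2)$-dimensional Hausdorff measure may be neglected.

The main step is to show that two walks on spheres which follow the same Brownian path cannot end up in disjoint open sets.

Keywords: Harmonic function; restricted mean value property; one circle problem; polar set; Green function; Hausdorff measure; walk on spheres

MSC: 31B05; 31B15; 28A78; 42B25; 60J45; 60J65
\end{abstract}

\section{Introduction}

In his problem book of 1968, J.E.~Littlewood asked whether a bounded continuous function on the unit disc is harmonic if it has, at each point, the mean value property for a single circle, or for a single disc; see \cite{Li}. Both questions make sense for any open set $U$ in $\R^d$.

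If $U$ is bounded and the function extends continuously to $\overline U$, the answer is positive, by classical results of Volterra and Kellogg \cite{Ke}. For functions without boundary values, partial answers were given by Huckemann \cite{Hu}, Baxter \cite{Ba}, Heath \cite{He} and Veech \cite{Ve}; see the survey \cite{NV}. Then Hansen and Nadirashvili proved that one \emph{ball} suffices in every dimension \cite{HNa1,HNa2}, whereas one \emph{circle} does not suffice in the disc \cite{HNa3}. Liouville theorems were obtained for balls in \cite{HNa4} and for circles in \cite{Ha}. As far as we know, the problem for \emph{spheres} in dimension $d\ge3$ has remained open, even for the unit ball.

We solve this problem. From now on $d\ge3$, $U\ne\emptyset$ is open in $\R^d$, and
\[
\rho(x):=\dist(x,\R^d\setminus U)\ \text{ if }U\ne\R^d,\qquad \rho(x):=|x|+M_0\ \text{ if }U=\R^d,
\]
where $M_0>0$ is arbitrary. So $\rho$ is $1$-Lipschitz. An open ball $D=B(x,r)$ is called \emph{admissible} if $\overline D\subset U$ and $r\le\rho(x)$. Let $\sigma_D$ be the normalized surface measure on $\partial D$. For a continuous function $f$ on $U$, let
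\[
E(f):=\{x\in U\colon \sigma_D(f)\ne f(x)\text{ for every admissible ball $D$ with center }x\}.
\]

\begin{theorem}\label{main}
Let $f$ be a bounded continuous function on $U$. If $E(f)$ is empty or, more generally, polar, then $f$ is harmonic.
\end{theorem}

The exceptional sets can be described in the terms of Hansen and Netuka \cite{HN}, whose paper was our starting point. Let $G(x,y):=\kappa|x-y|^{2-d}$, where $\kappa$ is chosen such that $-\Delta G(\cdot,y)$ is the Dirac mass at $y$. They call a Borel set \emph{$G$-semipolar} if it carries no measure $\lambda\neq0$ with a finite continuous potential $G\lambda$.

\begin{corollary}\label{exceptional}
For a Borel set $A$ in $U$, the following are equivalent.
\begin{itemize}
\item[\rm(i)] Every bounded continuous function $f$ on $U$ with $E(f)\subset A$ is harmonic.
\item[\rm(ii)] $A$ is $G$-semipolar.
\item[\rm(iii)] $A$ is polar.
\end{itemize}
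These statements hold if $A$ has finite $(d-2)$-dimensional Hausdorff measure.
\end{corollary}

The size of polar sets also explains why the plane is different. Follow a Brownian path, and mark the point where it leaves the ball attached to the previously marked point. This gives a transfinite \emph{walk on spheres}, along which $f$ is a martingale. The distribution of the centers used for steps of a given size has a bounded potential. In the plane, such a measure can live on a set of length zero. For $d\ge3$, it has finite energy for the kernel $|x-y|^{-1}$, and the corresponding spheres add up to an $L^2$-function. This leads to the following result; see Theorem \ref{two-walks} for the precise statement.

\begin{theorem}\label{intro-walks}
Two walks on spheres along the same Brownian path cannot, with positive probability, end up in disjoint open sets.
\end{theorem}

Several of our tools have a history. Transfinite iteration of means and the weight $\rho^{-2}$ are used in \cite{HNa1}, and random walks were applied to this problem in \cite{Ba,He,Ve}. Estimating an $L^2$-norm by pairwise intersections goes back to C\'ordoba \cite{Co}; for unions of spheres see Mitsis \cite{Mi}. Dimension three is critical for that method, since it leaves no room in the exponents. We get around this by adapting the maximal function argument behind M\"uller's theorem on the higher integrability of positive Jacobians \cite{Mu}; see also \cite{CLMS}.

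Section \ref{balls} contains two lemmas on families of balls. In Section \ref{crossing} we show that two families of spheres lying mostly in disjoint sets can hardly cross. Section \ref{walks} treats a single walk. In Section \ref{two} we show that the spheres of two walks must cross, which proves Theorem \ref{intro-walks}. The application to mean values is given in Section \ref{application}.

\section{Measures on the set of balls}\label{balls}

The letters $c,C$ stand for strictly positive constants depending only on $d$; further dependence is shown by subscripts. Lebesgue measure is denoted by $|\cdot|$ or $dz$. We always write $D=B(x,r)$, $D'=B(x',r')$ and $tD:=B(x,tr)$. The Green function of $D$ with pole at the center is
\[
g_D:=G(\cdot,x)-G\sigma_D=\kappa\bigl(|\cdot-x|^{2-d}-r^{2-d}\bigr)^+ .
\]
Its integral is $r^2/(2d)$. We shall often use that
\begin{equation}\label{green}
\begin{aligned}
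&g_D(z)\ge c|z-x|^{2-d}&&\text{if }|z-x|\le r/2,\\
&g_D(z)\ge c\,r^{1-d}(r-|z-x|)&&\text{if }|z-x|\le r,\\
&g_D(z)\le Cr^{1-d}(r-|z-x|)&&\text{if }r/2\le|z-x|\le r.
\end{aligned}
\end{equation}
Moreover,
\begin{equation}\label{cap}
\sigma_D(B(z,s))\le C(s/r)^{d-1},\qquad \sigma_D(B(z,s))\ge c(s/r)^{d-1}\ \text{ if }z\in\partial D,\ s\le r.
\end{equation}

Let $\mu$ be a Borel measure on the set of balls such that $\int r^2\,d\mu<\infty$. We define two functions and a measure on $\R^d$ by
\[
u_\mu:=\int g_D\,d\mu(D),\qquad \tilde u_\mu:=\int r^{2-d}1_{2D}\,d\mu(D),\qquad \sigma_\mu:=\int r^2\sigma_D\,d\mu(D).
\]
The total mass of $\sigma_\mu$ is $\|\sigma_\mu\|=\int r^2\,d\mu=2d\int u_\mu\,dz$.

Let $e:=|x-x'|$. We say that $D$ and $D'$ \emph{cross} if $|r-r'|<e<r+r'$. Then $\partial D\cap\partial D'$ is a $(d-2)$-sphere of some radius $h\le\min\{r,r'\}$. The angle $\vt$ between $z-x$ and $z-x'$ is the same for all its points $z$, and $eh=rr'\sin\vt$. Let $\gamma_{D,D'}$ be the surface measure on this $(d-2)$-sphere, divided by $\sin\vt$ and by the areas of $\partial D$ and $\partial D'$. Its mass is
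\begin{equation}\label{k}
k(D,D')=\frac{c_0\,h^{d-2}}{(rr')^{d-1}\sin\vt}=\frac{c_0\,h^{d-3}}{e\,(rr')^{d-2}},
\end{equation}
where $c_0$ depends only on $d$. If the balls do not cross, let $\gamma_{D,D'}:=0$ and $k(D,D'):=0$. By (\ref{cap}),
\begin{equation}\label{small}
r'r^{1-d}\le C\,r'^{\,2-d}\sigma_D(2D')\qquad\text{if $D,D'$ cross and }r'\le r.
\end{equation}

For $0<\delta\le1/2$, let $\mu^\delta$ be obtained from $\mu$ by replacing $D$ with $sD$, where $s$ is uniformly distributed on $[1-\delta,1]$. We call such measures \emph{smoothed}. Clearly $u_{\mu^\delta}\le u_\mu$, $\tilde u_{\mu^\delta}\le2^{d-2}\tilde u_\mu$, and $\sigma_{\mu^\delta}\to\sigma_\mu$ weakly as $\delta\to0$.

If $\mu_1,\mu_2$ are smoothed, then $\sigma_{\mu_1},\sigma_{\mu_2}$ have densities $\vp_1,\vp_2$. If, in addition, $u_{\mu_2}$ is finite everywhere, then
\begin{equation}\label{product}
\vp_1\vp_2\,dz=\iint r^2r'^2\,\gamma_{D,D'}\,d\mu_1(D)\,d\mu_2(D').
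\end{equation}
Indeed, concentric pairs form a null set, because $g_{D'}(x')=\infty$. For $x\ne x'$, we apply the coarea formula to $z\mapsto(|z-x|,|z-x'|)$. Its Jacobian is $\sin\vt$, which vanishes only on a line.

The next lemma is the step which fails in the plane.

\begin{lemma}\label{L2}
If $u_\mu\le M$ and $\tilde u_\mu\le M$, then $\sigma_\mu$ has a density $\vp$ such that $\int\vp^2\,dz\le CM\|\sigma_\mu\|$.
\end{lemma}

\begin{proof}
By weak compactness in $L^2$, we may assume that $\mu$ is smoothed. By (\ref{product}) and symmetry, it suffices to show that, for every ball $D$,
\begin{equation}\label{row}
\int_{r'\le r}r'^2k(D,D')\,d\mu(D')\le CM.
\end{equation}
Let $D'$ cross $D$, $r'\le r$. By (\ref{k}), $r'^2k(D,D')\le c_0r'r^{2-d}/e$. If $e\ge r/4$, this is at most $Cr'^{\,2-d}\sigma_D(2D')$, by (\ref{small}). If $e<r/4$, then $r'>3r/4$ and $e<r'/3$. Since $d\ge3$, we then have
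\[
r'^2k(D,D')\le Cr^{3-d}/e\le Ce^{2-d}\le Cg_{D'}(x).
\]
So the integral in (\ref{row}) is at most $C\sigma_D(\tilde u_\mu)+Cu_\mu(x)$.
\end{proof}

A bound for $\tilde u_\mu$ can be obtained by discarding a few balls.

\begin{lemma}\label{truncate}
Suppose that $\mu$ lives on balls contained in $B(0,1)$ and $u_\mu\le1$. For every $M\ge1$, there is a decomposition $\mu=\mu'+\mu''$ into positive measures such that $\tilde u_{\mu'}\le M$ and $\int u_{\mu''}\,dz\le C/M$.
\end{lemma}

\begin{proof}
Let $t(D)$ be the $\mu$-integral of $r'^{\,2-d}$ over all $D'$ with $r'\ge r$ and $|x'-x|\le4r'$. Let $\mu'$ be the restriction of $\mu$ to $\{t\le M\}$.

Fix $z$ and consider the balls $D$ with $t(D)\le M$ and $z\in2D$. Given one of them, all the others having at least the same radius are counted in $t(D)$. Letting the radius of $D$ approach its infimum, we get $\tilde u_{\mu'}(z)\le M$.

If $t(D)>M$, then $v:=\int r'^{\,2-d}1_{6D'}\,d\mu(D')>M$ on $D$. Hence $u_{\mu''}\le1_{\{v>M\}}$. Finally, $\int v\,dz\le C\|\sigma_\mu\|\le C$.
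\end{proof}

\section{Crossing families of spheres}\label{crossing}

In this section $A_1,A_2$ are disjoint open sets, and $\mu_1,\mu_2$ are measures on the balls contained in $B(0,1)$ such that
\begin{equation}\label{leak}
\sigma_{\mu_i}(\R^d\setminus A_i)\le\ve,\qquad i=1,2.
\end{equation}
Given $0<\theta<1$, we call a crossing pair \emph{transversal} if $\sin\vt>\theta$, and define
\[
\gamma:=\iint_{\text{transversal}}r^2r'^2\,\gamma_{D,D'}\,d\mu_1(D)\,d\mu_2(D').
\]

\begin{lemma}\label{transversal}
Let $M\ge1$ and suppose that $u_{\mu_i}\le M$ and $\tilde u_{\mu_i}\le M$, $i=1,2$. Then, for every $T>1$,
\[
\|\gamma\|\le\frac{C_{M,\theta}}{\log T}+2T\ve.
\]
\end{lemma}

\begin{proof}
a) We may assume that $\mu_1,\mu_2$ are smoothed. Indeed, the transversal pairs form an open set on which $k$ is continuous, so Fatou's lemma applies to $\|\gamma\|$ as $\delta\to0$. Since $A_i$ is open, also $\limsup_{\delta\to0}\sigma_{\mu_i^\delta}(\R^d\setminus A_i)\le\ve$.

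Let $\vp_i$ be the density of $\sigma_{\mu_i}$ and $\vp:=\vp_1+\vp_2$. Then $\gamma\le\vp_1\vp_2\,dz$, by (\ref{product}), and $\|\vp\|_2\le CM$, by Lemma \ref{L2}.

b) We claim that, for every ball $Q$ with radius $s$,
\begin{equation}\label{bilinear}
\gamma(Q)\le\frac C\theta\Bigl(s^{-d}\Bigl(\int_{2Q}\vp\,dz\Bigr)^2+M\int_{4Q}\vp\,dz\Bigr).
\end{equation}
Consider a transversal pair such that $\partial D\cap\partial D'$ meets $Q$. If $r,r'\ge s$, then, by (\ref{cap}),
\[
\gamma_{D,D'}(Q)\le\frac{Cs^{d-2}}{\theta(rr')^{d-1}}\le\frac C\theta\,s^{-d}\sigma_D(2Q)\,\sigma_{D'}(2Q).
\]
These pairs give the first term in (\ref{bilinear}).

If $r'<s$ and $r'\le r$, then $2D'\subset4Q$. By (\ref{k}) and (\ref{small}),
\[
r'^2\gamma_{D,D'}(Q)\le\frac C\theta\,r'r^{1-d}\le\frac C\theta\int_{4Q}r'^{\,2-d}1_{2D'}\,d\sigma_D.
\]
Integrating with respect to $\mu_2$, we get at most $C\theta^{-1}M\sigma_D(4Q)$. Integrating this with respect to $r^2d\mu_1$, we get the second term. The remaining case is symmetric.

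c) Let $\vp^\sharp$ be the uncentered Hardy--Littlewood maximal function of $\vp$. For $t\ge1$, the set $\Omega_t:=\{\vp^\sharp>t\}$ is open and bounded. By Vitali's lemma, there are disjoint balls $B(z_j,s_j)$, $s_j=\dist(z_j,\R^d\setminus\Omega_t)$, such that the balls $Q_j:=B(z_j,5s_j)$ cover $\Omega_t$. Every $Q_j$ meets the complement of $\Omega_t$. So the means of $\vp$ on $2Q_j$ and $4Q_j$ are at most $t$, and (\ref{bilinear}) yields
\[
\gamma(\Omega_t)\le C\theta^{-1}M\,t^2|\Omega_t|.
\]
By the maximal theorem, $\int_1^Tt^2|\Omega_t|\,dt/t\le\|\vp^\sharp\|_2^2\le CM^2$. Hence there is $t\in[1,T]$ with $\gamma(\Omega_t)\le C_{M,\theta}/\log T$.

Outside $\Omega_t$ we have $\vp\le T$ almost everywhere, and no point belongs to both $A_1$ and $A_2$. Thus
\[
\gamma(\R^d\setminus\Omega_t)\le T\int_{\R^d\setminus A_1}\vp_1\,dz+T\int_{\R^d\setminus A_2}\vp_2\,dz\le2T\ve.\qedhere
\]
\end{proof}

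The quantity we shall need is
\[
I(\mu_1,\mu_2):=\iint_{r'\le r}r^2\sigma_D(g_{D'})\,d\mu_1(D)\,d\mu_2(D').
\]

\begin{proposition}\label{no-crossing}
For every $\eta>0$, there exists $\ve>0$, depending only on $\eta$ and $d$, such that {\rm(\ref{leak})} and $u_{\mu_1},u_{\mu_2}\le1$ imply $I(\mu_1,\mu_2)\le\eta$.
\end{proposition}

\begin{proof}
Let $M\ge2$. We apply Lemma \ref{truncate} to $\mu_1$ with $M$, and to $\mu_2$ with $M^3$. Then $I(\mu_1'',\mu_2)\le\|\sigma_{\mu_1''}\|\le C/M$. By Lemma \ref{L2},
\[
I(\mu_1',\mu_2'')\le\int u_{\mu_2''}\,d\sigma_{\mu_1'}\le CM^{1/2}\|u_{\mu_2''}\|_2\le C/M.
\]

It remains to estimate $I(\mu_1',\mu_2')$. Let $\theta:=M^{-4}$ and $r'\le r$. If $D,D'$ do not cross, then $\sigma_D(g_{D'})=0$.

Suppose that they cross and $\sin\vt\le\theta$. From $e^2=(r-r'\cos\vt)^2+(r'\sin\vt)^2$ we obtain
\[
\dist(x',\partial D)=|e-r|\ge r'|\cos\vt|-r'\sin\vt\ge(1-2\theta)r'.
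\]
So $g_{D'}\le C\theta r'^{\,2-d}1_{D'}$ on $\partial D$, by (\ref{green}). These pairs contribute at most $C\theta M^3\|\sigma_{\mu_1}\|\le C/M$.

Finally, suppose that the pair is transversal. Then $e\le2r$ and $h\ge\theta r'/2$. By (\ref{cap}) and (\ref{k}),
\[
\sigma_D(g_{D'})\le Cr'r^{1-d}\le C_\theta\,r'^2k(D,D').
\]
Applying Lemma \ref{transversal} to $\mu_1',\mu_2'$, we conclude that
\[
I(\mu_1,\mu_2)\le C/M+C_M\bigl(1/\log T+T\ve\bigr).
\]
We choose first $M$, then $T$, and then $\ve$.
\end{proof}

\section{Walks on spheres}\label{walks}

Let $(Z_t)$ be Brownian motion with generator $\Delta$, starting at $y\in U$, with its usual filtration $(\F_t)$. Let $\tau_V$ denote the exit time from an open set $V$, and put
\[
\zeta:=\tau_U,\qquad H_t:=\int_0^t\rho(Z_s)^{-2}\,ds.
\]
Then $H_\zeta=\infty$ almost surely. Indeed, the successive exits from balls $B(z,\rho(z)/2)$, each centered at the previous exit point, all occur before $\zeta$. By scaling, the corresponding increments of $H$ dominate independent, identically distributed, strictly positive variables.

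A \emph{radius function} is a Borel function $R$ on $U$ such that all balls $B(x,R(x))$ are admissible. An \emph{initial ball} is a ball $D_\ast$ with $y\in D_\ast$ and $\overline{D_\ast}\subset U$. These data define stopping times $T_\xi$ for all countable ordinals $\xi$, as follows.

Let $T_0:=\tau_{D_\ast}$. If $T_\xi<\zeta$, let
\[
X_\xi:=Z_{T_\xi},\qquad D_\xi:=B(X_\xi,R(X_\xi)),\qquad T_{\xi+1}:=\inf\{t>T_\xi\colon Z_t\notin D_\xi\}.
\]
Otherwise $T_{\xi+1}:=\zeta$. At limit ordinals we take the supremum. The function $\xi\mapsto\E e^{-T_\xi}$ decreases strictly as long as $T_\xi<\zeta$ has positive probability. So there is a countable ordinal $\xi_0$ with $T_{\xi_0}=\zeta$ almost surely. We call $(X_\xi)$ a \emph{walk on spheres}. The intervals $[T_\xi,T_{\xi+1})$, $T_\xi<\zeta$, are its \emph{steps}. They partition $[T_0,\zeta)$, and each of them ends before $\zeta$.

Let $V$ be open and relatively compact in $U$, and let $\tau\le\tau_V$ be a stopping time. Let $S$ be the first of the times $T_\xi$ which is at least $\tau$; then $S<\zeta$. We define
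\[
\mu(\cdot):=\E\sum_{T_\xi<\tau}1_{\{D_\xi\in\,\cdot\,\}},\qquad u:=u_\mu,\qquad N:=\E H_\tau<\infty.
\]
By the strong Markov property, $u$ is the occupation density of $Z$ during $[T_0,S)$. Let $\nu$ be the distribution of $X_0$, and put
\[
u^\ast(p):=\sup\{u(z)\colon|z-p|<\rho(p)/4\},\qquad p\in U.
\]
Constants denoted by $C_\ast$ may depend on $\rho$, $y$ and $D_\ast$, but not on $V$ and $\tau$.

\begin{lemma}\label{balance}
The function $u$ is bounded, and
\begin{equation}\label{ustar}
\int_Uu^\ast\rho^{-2}\,dz\le C\int_Uu\rho^{-2}\,dz+C_\ast.
\end{equation}
Moreover, for every ball $D$,
\begin{multline}\label{bal}
r^{2-d}\int_{r'\le r}\Bigl(\int_Dg_{D'}\,dz\Bigr)d\mu(D')\\
\le Cr^2\Bigl(\int_{r'\le r}\sigma_D(g_{D'})\,d\mu(D')+\int_{r'>r}\sigma_{D'}(g_D)\,d\mu(D')+\nu(g_D)\Bigr).
\end{multline}
\end{lemma}

\begin{proof}
Let $\nu'$ be the distribution of $Z_S$. Let $\lambda$ be a finite measure such that $v:=G\lambda$ is bounded and continuous. Then $\lambda(g_{D'})=v(x')-\sigma_{D'}(v)$ for every ball $D'$. We sum over the steps by transfinite induction, using the strong Markov property at successors and dominated convergence at limit ordinals. This gives
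\begin{equation}\label{telescope}
\lambda(u)=\nu(v)-\nu'(v).
\end{equation}

Let $\lambda$ be normalized Lebesgue measure on a ball shrinking to a point. Since $u$ is lower semicontinuous, we obtain $u\le G\nu-G\nu'$ everywhere, with equality almost everywhere. The right side is subharmonic outside $\partial D_\ast$, and it is at most $G\nu\le C_\ast$. Hence $u^\ast(p)$ is at most $C$ times the mean of $u$ on $B(p,\rho(p)/2)$, unless this ball meets $\partial D_\ast$. The exceptional points $p$ form a relatively compact subset of $U$. So (\ref{ustar}) follows from Fubini's theorem.

Next, the potential of $1_D\,dz-|D|\sigma_D$ is $\psi:=(r^2-|\cdot-x|^2)^+/(2d)$. By (\ref{telescope}),
\[
\int_Du\,dz-|D|\sigma_D(u)\le\nu(\psi).
\]
For every ball $D'$,
\[
|D|\sigma_D(g_{D'})-\int_Dg_{D'}\,dz=\sigma_{D'}(\psi)-\psi(x')\le\sigma_{D'}(\psi).
\]
We integrate the second inequality over $\{r'>r\}$ and add it to the first. Since $\psi\le Cr^dg_D$, by (\ref{green}), we obtain (\ref{bal}).
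\end{proof}

Inequality (\ref{bal}) says that small steps inside $D$ can only be fed by spheres crossing $\partial D$ or by the starting distribution.

A single admissible sphere may run very close to the boundary of $U$. We now show that this rarely happens along a walk. For $K\ge4$, let
\[
u^K(z):=\int_{r\le K\rho(z)}g_D(z)\,d\mu(D),\qquad z\in U.
\]
Let $\pi$ be the measure $\rho(p)^{-d}\,dp$ on $U$.

\begin{lemma}\label{boundary}
There exists $K\ge4$, depending only on $d$, such that, for $0<\delta\le1/4$,
\begin{gather}
\int_Uu^\ast\rho^{-2}\,dz\le CN+C_\ast,\qquad \int_U(u-u^K)\rho^{-2}\,dz\le N/5+C_\ast,\label{time}\\
\int\sigma_D(\{\rho\le\delta r\})\,d\mu(D)\le\delta^{1/2}(CN+C_\ast).\label{landing}
\end{gather}
\end{lemma}

\begin{proof}
a) Fix $p\in U$, $0<\delta\le1/4$ and $s\in[1/2,1]$. Let $\ell:=\rho(p)$, and let $W$ be the closed ball with center $p$ and radius $\ell/10$. Let $F$ be the set of all $z\in U$ such that $\rho(z)\le2\delta\ell$ and $|z-x|\le\rho(x)$ for some $x\in W$. We claim that
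\begin{equation}\label{collar}
|F|\le C\delta\ell^d.
\end{equation}
On $F$ we have $\ell/2\le|z-p|\le2\ell$. Let $z,z'\in F$ lie on the same ray from $p$, with $z'$ closer to $p$, and let $x\in W$ satisfy $|z-x|\le\rho(x)$. Along the segment from $z'$ to $z$, the distance to $x$ grows at a rate of at least $2/3$. Therefore
\[
2\delta\ell\ge\rho(z')\ge\rho(x)-|z'-x|\ge\tfrac23|z-z'|,
\]
and (\ref{collar}) follows using polar coordinates.

b) If $\partial(sD)$ meets $\{\rho\le\delta r\}$, then $r\ge\rho(x)/2$. Let $\mu_p$ be the restriction of $\mu$ to the balls with $x\in W$ and $r\ge\rho(x)/2$. For these balls, $r$ is comparable to $\ell$ and $g_D(p)\ge c\ell^{2-d}$. So the mass of $\mu_p$ is at most $C\ell^{d-2}u^\ast(p)$.

It follows that $u_{\mu_p}$ and $\tilde u_{\mu_p}$ are at most $Cu^\ast(p)$ everywhere. Here we use the definition of $u^\ast$ on $B(p,\ell/4)$, and the bound $g_D\le C\ell^{2-d}$ elsewhere. The same estimates hold for the image of $\mu_p$ under $D\mapsto sD$. By Lemma \ref{L2}, (\ref{collar}) and the Cauchy--Schwarz inequality,
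\[
\int\sigma_{sD}(\{\rho\le\delta r\})\,d\mu_p\le\int\sigma_{sD}(F)\,d\mu_p\le C\delta^{1/2}\ell^{d-2}u^\ast(p).
\]

For every $x\in U$, the points $p$ with $|x-p|\le\rho(p)/10$ form a set of $\pi$-measure at least $c$. If $x\in V$, they lie in a fixed relatively compact set $V'$ in $U$. Integrating with respect to $\pi$, we get
\begin{equation}\label{shell}
\int\sigma_{sD}(\{\rho\le\delta r\})\,d\mu\le C\delta^{1/2}J^\ast,\qquad J^\ast:=\int_{V'}u^\ast\rho^{-2}\,dz<\infty.
\end{equation}

c) If $z\in D$ and $\delta r/2<\rho(z)\le\delta r$, then $r-|z-x|\le\rho(z)\le\delta r$. So, by (\ref{green}),
\[
\int_{\{\delta r/2<\rho\le\delta r\}}g_D\,\rho^{-2}\,dz\le\frac C\delta\int_{1-\delta}^1\sigma_{sD}(\{\rho\le\delta r\})\,ds.
\]
Let $K\ge4$. Using (\ref{shell}) and summing over $\delta=2^{-j}/K$, $j\ge0$, we obtain
\begin{equation}\label{huge}
\int_U(u-u^K)\rho^{-2}\,dz\le CK^{-1/2}J^\ast.
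\end{equation}

On the other hand, $\int u^K\rho^{-2}\,dz\le N+K^2$. Indeed, the time before $\tau$ contributes at most $N$. If $\tau$ lies inside a step of radius $r$, the rest of this step has conditional mean duration at most $r^2$, and only points with $\rho^{-2}\le K^2r^{-2}$ are counted.

Thus $J:=\int u\rho^{-2}\,dz$ is finite. By (\ref{ustar}), we can choose $K$ such that the right side of (\ref{huge}) is at most $J/6+C_\ast$. Then $J\le6N/5+C_\ast$. Now (\ref{time}) and (\ref{landing}) follow from (\ref{ustar}), (\ref{huge}) and (\ref{shell}).
\end{proof}

\section{Two walks along one Brownian path}\label{two}

\begin{theorem}\label{two-walks}
Let $(X^1_\xi)$ and $(X^2_\xi)$ be walks on spheres built from the same Brownian motion, with arbitrary radius functions and initial balls. Let $A_1,A_2$ be disjoint open sets. Almost surely, there is no $t<\zeta$ such that, for both $i=1$ and $i=2$,
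\[
X^i_\xi\in A_i\qquad\text{whenever }t<T^i_\xi<\zeta.
\]
\end{theorem}

\begin{proof}
Suppose the contrary.

a) \emph{Stopping the walks.} The event in question has positive probability for some fixed rational $t$. At time $t$, each walk is either still in its initial ball or in one of its steps. Afterwards it is a walk whose initial ball is the current one. By the Markov property at $t$, we may therefore change $y$ and the initial balls so that, with positive probability, \emph{all} points $X^i_\xi$ lie in $A_i$, $i=1,2$.

Let $V$ be open and relatively compact in $U$. Let $\tau$ be the minimum of $\tau_V$ and the first time $T^i_\xi$, for either $i$, at which $X^i_\xi\notin A_i$. Section \ref{walks} gives $\mu_i,\nu_i,u_i,u_i^\ast,u_i^K$ for each walk, and a common number $N=\E H_\tau$. Since $H_\zeta=\infty$, we have $N\to\infty$ as $V\uparrow U$. Of the steps of the $i$-th walk which start before $\tau$, at most one ends outside $A_i$. Hence
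\begin{equation}\label{one}
\int\sigma_D(\R^d\setminus A_i)\,d\mu_i\le1.
\end{equation}

Both $u_1$ and $u_2$ dominate the occupation density of $Z$ between $\max\{T_0^1,T_0^2\}$ and $\tau$. So $\int\min\{u_1,u_2\}\rho^{-2}\,dz\ge N-C_\ast$. Put
\[
\mu:=\mu_1+\mu_2,\qquad u:=u_1+u_2,\qquad u^\ast:=u_1^\ast+u_2^\ast.
\]
By (\ref{time}), for large $N$,
\begin{equation}\label{overlap}
\int_U\min\{u_1^K,u_2^K\}\rho^{-2}\,dz\ge N/2,\qquad\int_Uu^\ast\rho^{-2}\,dz\le CN.
\end{equation}
We also note that $u(z)\le u^\ast$ on $B(z,\rho(z)/5)$, so that
\begin{equation}\label{point}
u(z)\le C\rho(z)^{-d}\int_{B(z,\rho(z)/5)}u^\ast,\qquad z\in U.
\end{equation}

b) \emph{Choice of a location.} For $p\in U$ we write $\ell:=\rho(p)$. For $\Lambda\ge1$, let
\[
W_\Lambda:=\{x\in U\colon|x-p|\le\Lambda\ell,\ \rho(x)\ge\ell/\Lambda\}.
\]
Let $\mu^\Lambda$ and $\mu_i^\Lambda$ be the restrictions of $\mu$ and $\mu_i$ to the balls centered in $W_\Lambda$. We fix $L\ge48K$, to be chosen later, and define
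\begin{align*}
m(p)&:=\ell^{-2}\int_{B(p,\ell/2)}\min\{u_1^K,u_2^K\}\,dz,\\
a_\Lambda(p)&:=\ell^{-2}\int_{W_{5\Lambda}}u^\ast\,dz,\\
b(p)&:=\ell^{-1}\int_{B(p,6K\ell)\cap\{\rho<3\ell/L\}}u^\ast\rho^{-1}\,dz,\\
q(p)&:=\ell^{-1}\int_{B(p,5K\ell)}\rho\,d\nu_p,\qquad\text{where }\ \nu_p:=\nu_1+\nu_2+\int_{r\ge L\ell/2}\sigma_D\,d\mu,\\
w(p)&:=\sum_{i=1}^2\int\sigma_D(\R^d\setminus A_i)\,d\mu_i^L.
\end{align*}

If $z\in W_\Lambda$, then $\rho(z)$ and $\ell$ are comparable and $|z-p|\le C_\Lambda\rho(z)$. So Fubini's theorem, (\ref{overlap}) and (\ref{one}) give
\[
\int m\,d\pi\ge cN,\qquad\int a_\Lambda\,d\pi\le C_\Lambda N,\qquad\int w\,d\pi\le C_L.
\]

For $b$ and $q$ we use that, for $z\in U$ and $\alpha,t>0$, the integral of $1/\rho$ with respect to $\pi$ over $\{p\colon\rho(p)\ge\alpha(t+|p-z|)\}$ is at most $C_\alpha/t$. The points $z$ occurring in $b(p)$ satisfy $(6K+3)\ell\ge L\rho(z)+|p-z|$. Hence
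\[
\int b\,d\pi\le\frac CL\int_Uu^\ast\rho^{-2}\,dz\le CN/L.
\]
The points $z$ occurring in $q(p)$ satisfy $\rho(z)\le6K\ell$ and $11K\ell\ge\rho(z)+|p-z|$. If $r\ge L\ell/2$, they therefore satisfy $\rho(z)\le12Kr/L$. By (\ref{landing}), for large $N$,
\[
\int q\,d\pi\le C+C\int\sigma_D(\{\rho\le12Kr/L\})\,d\mu\le CL^{-1/2}N.
\]

Comparing these integrals, we find a point $p$ such that $m(p)>0$ and
\[
a_{2K}+L^{1/2}(b+q)+C_L^{-1}(a_L+Nw)\le Cm\qquad\text{at }p.
\]
All five quantities are invariant under dilations and homogeneous of degree one in the measures $\mu_i,\nu_i$. The inequalities (\ref{bal}) and (\ref{point}) are preserved by dilations and by multiplying these measures by a constant. So we may assume that $\ell=1$ and $m(p)=1$. Then, at $p$,
\begin{equation}\label{chosen}
a_{2K}\le C,\qquad b+q\le CL^{-1/2},\qquad a_L\le C_L,\qquad w\le C_L/N.
\end{equation}

c) \emph{Local bounds.} The measure $\mu^\Lambda$ lives on balls contained in $B(p,2\Lambda+1)$. We claim that
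\begin{equation}\label{local}
u_{\mu^\Lambda}(z)\le C_\Lambda\,a_\Lambda\,\rho(z),\qquad z\in U.
\end{equation}
For $z\in W_{4\Lambda}$, this follows from (\ref{point}).

Suppose that $z\notin W_{4\Lambda}$ lies in an admissible ball $D$ with $x\in W_\Lambda$. Then $\rho(z)<1/(4\Lambda)\le\rho(x)/4$. Hence $|z-x|\ge3\rho(x)/4$ and $r\ge1/(2\Lambda)$. By (\ref{green}), $g_D(z)\le C_\Lambda\rho(z)$. Further, $\frac12D\subset W_{4\Lambda}$, and the integral of $g_D$ over $\frac12D$ is at least $cr^2$. So these balls have total $\mu$-measure at most $C_\Lambda a_\Lambda$. This proves (\ref{local}).

Let $\D$ be the set of admissible balls centered in $W_{2K}$. Their closures lie in $B(p,5K)$. By (\ref{chosen}) and (\ref{local}),
\begin{equation}\label{outer}
u_{\mu^{2K}}\le C\rho\,1_{B(p,5K)}\le C,\qquad\int_\D r^2\,d\mu\le C.
\end{equation}

d) \emph{A lower bound.} Suppose that an admissible ball $D$ contains a point $z\in B(p,1/2)$ with $r\le K\rho(z)$. Then $|x-p|\le2K$ and $\rho(x)\ge\rho(z)/2\ge1/4$, so $D\in\D$. Since $m(p)=1$, we obtain
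\[
\int_\D\int_\D\Bigl(\int g_Dg_{D'}\,dz\Bigr)d\mu_1(D)\,d\mu_2(D')\ge\int_{B(p,1/2)}\min\{u_1^K,u_2^K\}^2\,dz\ge c.
\]
Interchanging the walks if necessary, we may assume that the pairs with $r'\le r$ contribute at least half of this integral.

For $0<\theta<1$, we have $g_D\le\kappa(\theta r)^{2-d}1_D+g_D1_{\theta D}$. The last function has integral at most $C\theta^2r^2$, so it contributes at most $C\theta^2$, by (\ref{outer}). Choosing $\theta$ small, we get
\begin{equation}\label{lower}
\int_\D r^{2-d}\int_{r'\le r}\Bigl(\int_Dg_{D'}\,dz\Bigr)d\mu_2(D')\,d\mu_1(D)\ge c,
\end{equation}
where $c$ does not depend on $L$ and $N$.

e) \emph{An upper bound.} We apply (\ref{bal}) to the second walk and integrate over $D\in\D$ with respect to $\mu_1$. On the right side, only balls $D'$ whose closure meets $\overline D$ matter. There are three kinds of them.

First, the balls with $x'\in W_L$ contribute at most
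\[
C\bigl(I(\mu_1^L,\mu_2^L)+I(\mu_2^L,\mu_1^L)\bigr).
\]

Second, let $\rho(x')<1/L$. Then $\rho<2/L$ on $\overline{D'}$, and hence $r\ge1/(2K)-2/L\ge1/(4K)>r'$. By (\ref{point}), Fubini's theorem and (\ref{cap}), the integral of $\sigma_D(g_{D'})$ over these balls is at most
\[
\sigma_D\bigl(u1_{\{\rho<2/L\}}\bigr)\le C\int_{B(p,6K)\cap\{\rho<3/L\}}u^\ast(z)\,\rho(z)^{-d}\,\sigma_D\bigl(B(z,\rho(z)/4)\bigr)\,dz\le Cb(p).
\]
By (\ref{outer}), their total contribution is at most $Cb(p)$.

Third, let $|x'-p|>L$. Then $r'\ge L-5K\ge L/2>r$. By (\ref{outer}), these balls and the term $\nu_2(g_D)$ together contribute at most
\[
C\int_\D r^2\nu_p(g_D)\,d\mu_1(D)\le C\int u_{\mu^{2K}}\,d\nu_p\le Cq(p).
\]

Combining these bounds with (\ref{lower}) and (\ref{chosen}), we obtain
\begin{equation}\label{final}
c\le L^{-1/2}+I(\mu_1^L,\mu_2^L)+I(\mu_2^L,\mu_1^L),
\end{equation}
where $c$ depends only on $d$. We fix $L$ such that $L^{-1/2}\le c/2$.

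The measures $\mu_i^L$ live on balls contained in $B(p,2L+1)$. By (\ref{chosen}) and (\ref{local}),
\[
u_{\mu_i^L}\le C_L,\qquad\sigma_{\mu_i^L}(\R^d\setminus A_i)\le C_L/N.
\]
After a rescaling which depends only on $L$, Proposition \ref{no-crossing} shows that the last two terms in (\ref{final}) tend to $0$ as $N\to\infty$. This is a contradiction.
\end{proof}

\section{Application to the mean value property}\label{application}

\begin{proof}[Proof of Theorem \ref{main}]
a) The pairs $(x,r)$ such that $D=B(x,r)$ is admissible and $\sigma_D(f)=f(x)$ form a countable union of compact sets $\Gamma_n$. For $x\notin E(f)$, let $n$ be the first index such that $x$ lies in the projection of $\Gamma_n$, and let $R(x)$ be the largest $r$ with $(x,r)\in\Gamma_n$. On the Borel set $E(f)$, let $R:=\rho/2$. Then $R$ is a radius function.

b) Consider the walk given by $R$ and some initial ball $D_\ast$. Since $E(f)$ is polar, almost surely no $X_\xi$ belongs to it. Let $(V_n)$ be an increasing exhaustion of $U$ by relatively compact open sets, and let $S_n$ be the first of the times $T_\xi$ which is at least $\tau_{V_n}$.

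By transfinite induction, $\xi\mapsto f(Z_{T_\xi\wedge S_n})$ is a bounded martingale. At successors we use the mean value property. At limit ordinals we use the continuity of $f$ and $S_n<\zeta$. Thus
\[
\E[f(Z_{S_n})\mid\F_{T_\xi}]=f(X_\xi)\qquad\text{on }\{T_\xi\le S_n\}.
\]
Each $S_n$ is one of countably many times $T_\xi$. So $(f(Z_{S_n}))_n$ is a bounded martingale. Its limit $Y$ is $\F_\zeta$-measurable, and $\E[Y\mid\F_{T_\xi}]=f(X_\xi)$ on $\{T_\xi<\zeta\}$. Since martingales of the Brownian filtration are continuous, we conclude that
\begin{equation}\label{limit}
f(X_\xi)\to Y\ \text{ as }T_\xi\uparrow\zeta,\qquad\E Y=\E f(Z_{\tau_{D_\ast}}).
\end{equation}

c) Let $D$ be any ball with $\overline D\subset U$, and let $y\in D\setminus E(f)$. We start $Z$ at $y$ and consider the two walks with initial balls $B(y,R(y))$ and $D$. Let $Y_1,Y_2$ be their limits in (\ref{limit}).

Suppose that $Y_1<Y_2$ with positive probability. Then there is a real number $\alpha$ such that $Y_1<\alpha<Y_2$ with positive probability. This contradicts Theorem \ref{two-walks} for the open sets $\{f<\alpha\}$ and $\{f>\alpha\}$. By symmetry, $Y_1=Y_2$ almost surely, and therefore
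\[
f(y)=\E Y_1=\E Y_2=\E f(Z_{\tau_D}).
\]
So $f$ coincides on the dense subset $D\setminus E(f)$ of $D$ with the Poisson integral of its values on $\partial D$. By continuity, $f$ is harmonic on $D$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{exceptional}]
By Theorem \ref{main}, (iii) implies (i).

If (ii) fails, there is a measure $\lambda\ne0$ with compact support in $A$ such that $G\lambda$ is bounded and continuous; see \cite[Remarks 3.2]{HN}. Its restriction $f$ to $U$ is harmonic outside the support of $\lambda$, so $E(f)\subset A$. But $f$ is not harmonic on $U$. Thus (i) implies (ii).

It is classical that $G$-semipolar Borel sets are polar, and that sets of finite $(d-2)$-dimensional Hausdorff measure are polar; see \cite[Proposition 4.1 and Section 5.1]{HN}.
\end{proof}

The result for spheres implies the corresponding result for all rotation invariant means.

\begin{corollary}\label{radial}
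Let $f$ be bounded and continuous on $U$. Suppose that, for every $x\in U$ outside a polar set, there is a probability measure $m_x$ on the interval of radii admissible at $x$ such that
\[
f(x)=\int\sigma_{B(x,r)}(f)\,dm_x(r).
\]
Then $f$ is harmonic. If $U=\R^d$, then $f$ is constant.
\end{corollary}

\begin{proof}
The continuous function $r\mapsto\sigma_{B(x,r)}(f)-f(x)$ has mean zero on an interval, so it has a zero there. Hence $E(f)$ is polar. The last statement is Liouville's theorem.
\end{proof}

\begin{remarks}{\rm
1. For $d\ge3$, Corollary \ref{radial} contains the theorems of \cite{HNa1,HNa2,HNa4} on volume means in the case of bounded continuous functions. For volume means, \cite{HNa1,HNa2} also treat unbounded functions having a harmonic majorant of their absolute value. We have not proved the analogue of this for spheres.

2. Continuity cannot be omitted. The sign of the first coordinate has the mean value property for one admissible sphere around each point.

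3. On $\R^d$, some restriction on the radii is needed. The function
\[
f(x):=\frac{|x|}{1+|x|}\sin\log(1+|x|)
\]
has values in $(-1,1)$. Its means on large spheres around any fixed point oscillate, with upper limit $1$ and lower limit $-1$. So, for every $x$, one of them equals $f(x)$.

4. By the counterexample in \cite{HNa3}, Theorem \ref{main} is false for $d=2$.
}\end{remarks}

\end{document}
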